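\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{eg}[thm]{Example}
\numberwithin{equation}{section}
\newcommand\sF{\mathscr F}\newcommand\sG{\mathscr G}
\newcommand\C{\mathbb C}\newcommand\Q{\mathbb Q}
\newcommand\cO{\mathcal O}\newcommand\cW{\mathcal W}
\newcommand\cX{\mathcal X}\newcommand\cY{\mathcal Y}
\newcommand\bK{\mathbf K}\newcommand\bL{\mathbf L}\newcommand\bM{\mathbf M}
\newcommand\bN{\mathbf N}\newcommand\bP{\mathbf P}\newcommand\bQ{\mathbf Q}
\newcommand\bR{\mathbf R}\newcommand\bJ{\mathbf J}\newcommand\bH{\mathbf H}
\newcommand\bG{\mathbf\Gamma}\newcommand\fa{\mathfrak a}
\newcommand\ov{\overline}\newcommand\ve{\varepsilon}
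\DeclareMathOperator\ord{ord}\DeclareMathOperator\vol{vol}
\DeclareMathOperator\dv{div}\DeclareMathOperator\wt{wt}\DeclareMathOperator\Wr{Wr}

\title{Boundedness of log canonical models of foliations in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider foliations $\sF$ with ample canonical divisor on $n$-dimensional varieties $X$ of klt type. We prove that the log canonical ones of rank one are bounded if $K_\sF^n$ is fixed and $K_X\cdot K_\sF^{n-1}$ is bounded from above, and that the canonical ones of any rank are bounded if both numbers are fixed. In particular, both classes are bounded once the Hilbert function is fixed.
\end{abstract}

\maketitle

\section*{Introduction}
A moduli theory for foliations of general type requires their models to be bounded in terms of numerical data. For surfaces, canonical models were constructed by McQuillan \cite{McQ08}, and Hacon and Langer \cite{HL21} proved that those with a given Hilbert function $\chi(mK_\sF)$ are birationally bounded. Chen bounded their minimal partial du Val resolutions, first for canonical models \cite{Che21a} and then for models with mild log canonical singularities \cite{Che21b}. For canonical models, Passantino \cite{Pas24} replaced the Hilbert function by $K_\sF^2$, $K_X\cdot K_\sF$ and the index. Further results for surfaces use the adjoint divisors $K_X+tK_\sF$ \cite{PS19,SS23,SSV25,CZ26}. In higher dimension, boundedness has been studied for algebraically integrable foliations; see \cite{CHL25,Fan25}.

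The proof in \cite{Che21b} reads off the index of $K_\sF$ from the Hilbert function, using the classification of surface singularities. No such classification is available in general, and the index is a delicate invariant.

\begin{eg}
Let $\sG$ be a foliation on a smooth projective surface $W$ with a singular point $px\partial_x+qy\partial_y$, where $p,q$ are coprime positive integers. On the weighted blowup $(X,\sF)$, the divisor $K_\sF$ has index $pq$, while
\[K_\sF^2=K_\sG^2-\tfrac1{pq},\qquad K_X\cdot K_\sF=K_W\cdot K_\sG+\tfrac{p+q-1}{pq}.\]
\end{eg}

We extend the boundedness theorem of \cite{Che21b} to every dimension, using only the two leading coefficients of the Hilbert function. A normal variety $X$ is \emph{of klt type} if $(X,\Delta)$ is klt for some $\Delta$. Our first result concerns rank one. (See Section~\ref{s:one}.)

\begin{thm}\label{A}
Fix $n$, $v$ and $w$. Consider log canonical foliations $\sF$ of rank one on $n$-dimensional projective varieties $X$ of klt type such that $K_\sF$ is ample, $K_\sF^n=v$ and $K_X\cdot K_\sF^{n-1}\le w$. There is an $m=m(n,v,w)$ such that $mK_\sF$ is Cartier and very ample. In particular, these $(X,\sF)$ are bounded.
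\end{thm}

For canonical singularities, a different argument works in every rank. (See Section~\ref{s:any}.)

\begin{thm}\label{B}
Fix $n$, $v$ and $w$. Consider canonical foliations $\sF$ of any rank on $n$-dimensional projective varieties $X$ of klt type such that $K_\sF$ is ample, $K_\sF^n=v$ and $K_X\cdot K_\sF^{n-1}=w$. There is an $m=m(n,v,w)$ such that $mK_\sF$ is Cartier and very ample. In particular, these $(X,\sF)$ are bounded.
\end{thm}

By Riemann--Roch, $\chi(mK_\sF)$ determines $n$, $K_\sF^n$ and $K_X\cdot K_\sF^{n-1}$. So both classes are bounded when the Hilbert function is fixed. In rank one we also treat varieties which are not of klt type. Part (2) below contains \cite[Theorem 0.2]{Che21b}.

\begin{cor}\label{C}
Fix $n$, $v$ and $w$.
\begin{enumerate}
\item If $X$ is only assumed to be normal in Theorem~\ref{A}, then the $(X,\sF)$ have resolutions which form a bounded family.
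\item The minimal partial du Val resolutions of the log canonical models of foliated surfaces, in the sense of \cite{Che21b}, with $K_\sF^2=v>0$ and $K_X\cdot K_\sF\le w$ are bounded.
\end{enumerate}
\end{cor}

The condition on $K_X\cdot K_\sF^{n-1}$ cannot be dropped \cite[Example 4.1]{Pas24}. One would like a single theorem for log canonical foliations of any rank on any normal variety. We do not prove this: we treat neither non-canonical singularities in rank at least two, nor the boundedness of $X$ itself in Corollary~\ref{C}(1).

As in \cite{HMX13,HMX14}, we first prove birational boundedness and then compare the members of a family with its generic fibre. The first step follows the plan of Spicer and Svaldi \cite{SS23} for surfaces, which combines $K_X+tK_\sF$ with Birkar's theorems. In rank one, we then construct a model of the generic fibre with log canonical singularities, run McQuillan's minimal model program, and show that nefness is open. In higher rank no such model is used. Instead we show that a linear series closed under Wronskians is almost complete, and use this to deform one canonical model to the generic fibre. Wronskians along leaves appear in \cite{Per01,Ete21}, and our first-order volume estimate is modelled on \cite{BFJ09}.

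\section{Preliminaries}
We work over $\C$ and assume $n\ge2$, the case of curves being classical. We use \cite{KM98,BCHM10} freely. Log discrepancies are denoted by $A_X(E)$ and $A_{X,B}(E)$.

\subsection{b-divisors}
Let $K$ be a function field of dimension $n$. A \emph{model} is a normal projective variety with function field $K$. A b-divisor $\bP$ has a rational coefficient $\bP(E)$ along each prime divisor $E$ of each model $Y$, and a trace $\bP_Y$. It is \emph{Cartier} if it is the system $\ov D$ of pullbacks of a $\Q$-Cartier divisor $D$ on a model. Nef and semiample b-divisors are always Cartier here.

For a finite-dimensional subspace $0\ne U\subset K$, put $\bM(U)=\max_{0\ne f\in U}(-\dv f)$, and let $U^p$ be the span of the $p$-fold products. We call $U$ \emph{birational} if it defines a birational map. The maximum of two Cartier (resp. semiample) b-divisors is Cartier (resp. semiample).

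\begin{lem}\label{ineq}
Let $\bP,\bQ,\bP_l,\bQ_l$ be nef, and let $D$ be $\Q$-Cartier on a model $Y$.
\begin{enumerate}
\item If $\bP_Y\le D$, then $\bP\le\ov D$.
\item If $\bQ\le\bP$, then $\bP^n-\bQ^n\ge(\bP-\bQ)\cdot\bQ^{n-1}\ge0$.
\item If $D$ is big, then $\vol(D)(\bQ^n)^{n-1}\le(\ov D\cdot\bQ^{n-1})^n$.
\item $\vol(\bQ-\bP)\ge\bQ^n-n\bP\cdot\bQ^{n-1}$.
\item If $\bP_l^n$, $\bQ_l^n$ and $\bP_l\cdot\bQ_l^{n-1}$ have the same positive limit and $\eta>0$, then $\bQ_l-(1-\eta)\bP_l$ is big for $l\gg0$.
\item If $\bQ\le\bP$ and $\bQ^n=\bP^n>0$, then $\bQ=\bP$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) is the negativity lemma, and (2) follows by factoring $\bP^n-\bQ^n$. Parts (3), (4) and (5) follow from the inequalities of Khovanskii--Teissier, Siu and Diskant; see \cite{BFJ09}, in particular Theorem F. Part (6) follows from (2) and (5).
\end{proof}

\subsection{Foliations and Wronskians}
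A foliation $\sF$ of rank $r\ge1$ is an $r$-dimensional $K$-subspace of $\mathrm{Der}_\C K$ closed under the bracket. It defines a saturated subsheaf of the tangent sheaf of each model. Choose a transcendence basis $x_1,\dots,x_n$ such that $dx_1,\dots,dx_r$ are independent on $\sF$. The divisors of $dx_1\wedge\dots\wedge dx_n$ and of $(dx_1\wedge\dots\wedge dx_r)|_\sF$ are b-divisors $\bK$ and $\bK_\sF$.

Put $\ve(E)=0$ if $E$ is invariant and $\ve(E)=1$ otherwise. A pair $(\sF,D)$ with $L=K_\sF+D$ $\Q$-Cartier is \emph{log canonical} (lc) if $\ov L(E)\le\bK_\sF(E)+\ve(E)$ for all $E$. The foliation is \emph{canonical} if $\ov{K_\sF}\le\bK_\sF$.

Let $\partial_1,\dots,\partial_r$ be the basis of $\sF$ dual to $dx_1,\dots,dx_r$. For $p\ge1$, put $N=\binom{p+r}r$, $e=\frac{Np}{r+1}$, and
\[\Wr^\sF_p(f_1,\dots,f_N)=\det(\partial^If_j)_{|I|\le p,\ j\le N}.\]
Multiplying all $f_j$ by $g$ multiplies this determinant by $g^N$. Changing the basis of $\sF$ multiplies it by the $e$-th power of the determinant of the change. Hence, for an integral divisor $D$ on any model,
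\begin{equation}\label{W1}
f_1,\dots,f_N\in H^0(D)\ \Longrightarrow\ \Wr_p^\sF(f_1,\dots,f_N)\in H^0(ND+eK_\sF).
\end{equation}
For the same reason, if the $f_j$ are the monomials of degree $p$ in $a_0,\dots,a_r$, then, up to a nonzero constant,
\begin{equation}\label{W2}
\Wr_p^\sF(gf_1,\dots,gf_N)=g^N\,\Wr_1^\sF(a_0,\dots,a_r)^e.
\end{equation}
We write $\Wr^T_p$ when the foliation is all of $\mathrm{Der}_\C K$.

\subsection{Bounded families}\label{s:bdd}
A set of foliated varieties is \emph{bounded} if its members occur, with their foliations, as fibres of finitely many projective families carrying a foliation tangent to the fibres.

A foliation on an embedded projective variety is determined by its Gauss map, whose Pl\"ucker coordinates are the Wronskians $\Wr_1^\sF$ of the coordinates. By the theory of Chow varieties, a set is bounded if and only if its members have embeddings for which the graphs of the Gauss maps have bounded degree. So it suffices to show that every sequence has a bounded subsequence. By \eqref{W1}, it also suffices that $K_\sF^n$ is bounded and a fixed multiple of $K_\sF$ is very ample.

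A sequence $(t_i)$ in a variety $T$ is \emph{generic} if each proper closed subset contains $t_i$ for only finitely many $i$. \emph{Shrinking} $T$ means replacing it by a variety \'etale over it, lifting the $t_i$, and discarding finitely many of them.

\subsection{Results from birational geometry}
Coefficients are \emph{standard} if they lie in $\{1-1/k: k\ge 1\}\cup\{1\}$. A \emph{complement} of $(X,\Delta)$ is a $B\ge\Delta$ with $(X,B)$ lc and $K_X+B\sim_\Q0$.

\begin{thm}\label{bg}
Fix $n$ and $\epsilon>0$. In dimension at most $n$ the following hold, with constants depending only on $n$ and $\epsilon$.
\begin{enumerate}
\item \cite[Theorem 1.7 and 6.1]{Bir19} If $X$ is of Fano type, $\Delta$ is standard and $(X,\Delta)$ has a complement, then it has one with $M(K_X+B)\sim0$.
\item \cite{Bir21} The $\epsilon$-lc Fano varieties are bounded.
\item \cite[Theorem 1.1]{Bir23a} If $X$ is projective and $\epsilon$-lc, $N$ is a nef and big integral divisor, and $N-K_X$ is pseudo-effective, then $|mN|$ is birational.
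\item \cite{Bir23b} If $X\to Z$ is a $\Q$-factorial $\epsilon$-lc Mori fibre space, then $Z$ is $\delta$-lc, and the fibres over its codimension one points have bounded multiplicities.
\item \cite[Theorems 1.1 and 1.5]{HMX14} The lc thresholds of effective integral divisors on klt varieties satisfy the ACC. If projective lc pairs with $K_X+B\equiv0$ have coefficients in a fixed DCC set, then these lie in a finite subset.
\end{enumerate}
\end{thm}

\section{Twisted forms on varieties of Fano type}
Let $\omega\ne0$ be a rational $q$-form, $q\ge0$. Let $\ord_E\omega$ and $\ord^{\log}_E\omega$ be its orders along $E$ as a section of $\Omega^q$ and of $\Omega^q(\log E)$. If $\ord_E\omega=0$, then $\ord_E^{\log}\omega$ is $1$ when the pullback of $\omega$ to $E$ vanishes, and $0$ otherwise. For a boundary $B=\sum b_EE$ on $X$, put
\[N(\omega,B)=-\sum_{E\subset X}\big((1-b_E)\ord_E\omega+b_E\ord_E^{\log}\omega\big)E.\]
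This divisor decreases when $B$ increases, and it commutes with crepant finite pullback.

If $\Phi$ is a general fibre of a contraction, then $N(\omega,B)|_\Phi\ge N(\omega_\Phi,B|_\Phi)$ for some form $\omega_\Phi\neq0$. Indeed, take a nonzero coefficient of the leading term of $\omega$ for the filtration by forms from the base.

Suppose that $X$ is $\Q$-factorial and $(X,S)$ is lc with $S$ reduced. Reflexive logarithmic forms on an lc pair pull back to logarithmic forms on a log resolution \cite[Theorem 1.5]{GKKP11}. Applying this on the index one cover of $N(\omega,S)$ gives
\begin{equation}\label{gkkp}
\nu_{X,S}(E):=\ord^{\log}_E\omega+\ov{N(\omega,S)}(E)\ge0\quad\text{for all $E$ over $X$.}
\end{equation}

\subsection{Positivity and adjunction}
\begin{lem}\label{psef}
If $(X,B)$ is projective and lc with $K_X+B\sim_\Q0$, then $N(\omega,B)$ is pseudo-effective.
\end{lem}
\begin{proof}
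On a log resolution $Y$, let $B_Y$ be the strict transform of $B$ plus the reduced exceptional divisor. Then $K_Y+B_Y$ is equivalent to an effective exceptional divisor. By \cite{CP19}, every quotient of a tensor power of the orbifold cotangent bundle of $(Y,B_Y)$ has non-negative degree on the movable classes of $Y$. The form $\omega$ spans a subsheaf of class $-N(\omega,B_Y)$ of the $q$-th exterior power. So $c(K_Y+B_Y)+N(\omega,B_Y)$ is pseudo-effective for some $c$. Now push forward to $X$.
\end{proof}

\begin{lem}\label{adj}
Let $(X,B)$ be $\Q$-factorial and lc, and let $S$ be a component of $\lfloor B\rfloor$ with $(X,S)$ plt. Write $(K_X+B)|_S=K_S+B_S$, and rescale $\omega$ by a function so that $\ord_S^{\log}\omega=0$. Then $N(\omega,B)|_S\ge N(\omega_S,B_S)$ for some form $\omega_S\ne0$ on $S$.
\end{lem}
\begin{proof}
Let $\omega_S$ be the residue of $\omega$ if this is nonzero, and the restriction of $\omega$ otherwise. We compare coefficients at a general point of a prime divisor $P\subset S$. There $(X,S)$ is a cyclic quotient of a smooth pair, so we may assume that $X$ and $S$ are smooth. Dividing by a function, we may assume that $\omega$ is a section of $\Omega^q(\log S)$ without divisorial zeros. Then $\omega_S$ is regular, and $-N(\omega,B)=\sum b_jB_j$, the sum being over the components $B_j\ne S$ of $B$ to which $\omega$ pulls back as zero.

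If no $B_j$ contains $P$, we are done. Otherwise, taking the residue or the restriction along $P$ on the normalization of $B_j$ shows that $\omega_S$ pulls back to zero on $P$. Thus $\ord^{\log}_P\omega_S\ge1$. So the coefficient of $P$ in $-N(\omega_S,B_S)$ is at least its coefficient in $B_S\ge\sum b_jB_j|_S$.
\end{proof}

\subsection{Effective non-vanishing}
\begin{lem}\label{nefweil}
There is an $m=m(n,\epsilon)$ such that $|mN|\ne\emptyset$ for every nef integral divisor $N$ on a $\Q$-factorial $\epsilon$-lc variety $X$ of Fano type of dimension at most $n$.
\end{lem}
\begin{proof}
We use induction on the dimension. If $N$ is big, apply Theorem~\ref{bg}(3). Otherwise $N$ defines a fibration $X\to Z$. A $K_X$-MMP over $Z$ ends with an $\epsilon$-lc Mori fibre space $g:X'\to Z'$ and does not change the sections of multiples of $N$.

On a general fibre $\Phi$, the transform $N'$ is torsion, say of order $k$. Its index one cover is an $\epsilon$-lc Fano variety of volume $k\vol(-K_\Phi)$, so $k$ is bounded by Theorem~\ref{bg}(2). Thus $kN'\sim g^*N_1$ for a nef $\Q$-divisor $N_1$ on $Z'$, which is $\Q$-factorial and of Fano type. By Theorem~\ref{bg}(4), $Z'$ is $\delta$-lc and a bounded multiple of $N_1$ is integral. We conclude by induction.
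\end{proof}

\begin{prop}\label{nv}
There is an $m=m(n)$ with the following property. Let $X$ be projective of Fano type, of dimension at most $n$, and let $\Delta$ be a standard boundary which has a complement. Then $H^0(X,\lfloor mN(\omega,\Delta)\rfloor)\ne0$ for every $\omega$.
\end{prop}
\begin{proof}
Take $B$ and $M$ as in Theorem~\ref{bg}(1). It suffices to treat $N=N(\omega,B)$. We keep the letters $B$ and $N$ for the corresponding divisors on crepant models. Extracting lc places of $(X,B)$ preserves the Fano type property.
\begin{enumerate}
\item \emph{Claim.} There is a $\Q$-factorial dlt model $Y$ such that $\ov{N_Y}(E)=-\ord_E^{\log}\omega$ for every lc place $E$.

Let $(Y_1,\Sigma_1)$ be a log resolution, and let $I$ be the fractional ideal of coefficients of $\omega$ in $\Omega^q(\log\Sigma_1)$. Each lc place $E$ is toroidal over $(Y_1,\Sigma_1)$, so $\ord^{\log}_E\omega=\ord_EI$. Take a higher log resolution which principalizes $I$ and resolves $\dv\omega$. On it, $N=-\dv I$ near the generic point of each lc centre. The MMP from this resolution to a dlt model is an isomorphism at these points.

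\item By Lemma~\ref{psef}, an $N$-MMP from $Y$ ends with a model $Y'$ on which $N$ is nef. We claim that the equality in (1) persists.

Let $\rho:Y^\dagger\to Y'$ be a $\Q$-factorial dlt model containing the lc place $E$. By Lemmas~\ref{psef} and \ref{adj}, $N_{Y^\dagger}|_S$ is pseudo-effective for each exceptional divisor $S$. Suppose that $G=N_{Y^\dagger}-\rho^*N_{Y'}$ has positive part $G^+\ne0$. Cut $Y'$ by general hyperplanes until $\rho(G^+)$ is finite, and then cut $Y^\dagger$ down to a surface. There $0\le G\cdot G^+\le(G^+)^2<0$, which is absurd. Hence
\[-\ord_E^{\log}\omega\le\ov{N_{Y'}}(E)\le\ov{N_Y}(E)=-\ord_E^{\log}\omega.\]

\item Let $Y''\to Y'$ be a $\Q$-factorial extraction of the divisors with $A_{Y'}(E)<1/M$. These are lc places, so the pullback of $MN_{Y'}$ is integral by (2). It is nef, and $Y''$ is $\frac1M$-lc. Apply Lemma~\ref{nefweil}, pull the section back to $Y$, and push it to $X$.\qedhere
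\end{enumerate}
\end{proof}

\begin{prop}\label{member}
There is an $m=m(n)$ with the following property. Let $X\to Z$ be a projective contraction with $Z$ affine and $X$ $\Q$-factorial klt of dimension $n$. Let $(X,S)$ be lc with $S$ reduced, $D\ge0$ an integral divisor, $N=N(\omega,S)$, and $s\in(0,1)\cap\Q$. Assume that $N+D$ is ample, $-(K_X+S+s(N+D))$ is nef over $Z$, and
\[A_{X,S}(E)\ge s\big(\nu_{X,S}(E)+\ord_ED\big)\quad\text{for all }E.\]
Then $(X,S+s(D+\frac1mG))$ is lc for some $G\in|mN|$.
\end{prop}
\begin{proof}
Take $m$ from Proposition~\ref{nv}. Applied to a general fibre, that proposition gives $|mN|\ne\emptyset$. Let $G$ be a general member. Suppose that the lc threshold $\lambda$ of $D+\frac1mG$ with respect to $(X,S)$ is less than $s$.
\begin{enumerate}
\item The pair $(X,S+\lambda(D+\frac1mG))$ is log Fano over $Z$. By tie-breaking, it has an lc place $E$ with $\ord_E(D+\frac1mG)>0$ and the following property: on a $\Q$-factorial model $Y\to X$ extracting at most $E$, there is a plt pair $(Y,E+\Gamma)$ which is log Fano over $Z$. Let $S_Y$ be the union of $E$ and the strict transform of $S$. Then $(Y,S_Y)$ has a complement over $Z$.

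\item Put $N_Y=N(\omega,S_Y)$. It is pseudo-effective over $Z$ by Lemma~\ref{psef}. Run an $N_Y$-MMP over $Z$. By \eqref{gkkp} it does not contract $E$. Complements persist. So does the existence of $\Gamma$: pass to a plt complement containing a small multiple of the transform of a general ample divisor from the final model. Hence, in order to find a member of $|mN_Y|$ not containing $E$, we may assume that $N_Y$ is nef.

\item Let $\Phi$ be a general fibre of the Stein factorization of $E\to Z$. It is of Fano type, and the different of $(Y,S_Y)$ restricts to a standard boundary on $\Phi$ which has a complement. By Lemma~\ref{adj} and Proposition~\ref{nv}, $H^0(E,\lfloor mN_Y|_E\rfloor)\ne0$. The sequence
\[0\to\cO_Y(mN_Y-E)\to\cO_Y(mN_Y)\to\cO_E(\lfloor mN_Y|_E\rfloor)\to0\]
is exact in codimension two, hence everywhere, as the first two sheaves are Cohen--Macaulay \cite[Corollary 5.25]{KM98}. Since $mN_Y-E-(K_Y+\Gamma)$ is ample, Kawamata--Viehweg vanishing lifts our section to $Y$.

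\item We obtain a member of $|mN|$ of order $m\nu_{X,S}(E)$ along $E$. The moving part of $G$ has coefficient less than one, so it contains no lc centre on a log resolution. Thus $\ord_EG\le m\nu_{X,S}(E)$, and
\[A_{X,S}(E)=\lambda\ord_E(D+\tfrac1mG)<s\big(\ord_ED+\nu_{X,S}(E)\big),\]
a contradiction.\qedhere
\end{enumerate}
\end{proof}

For a foliation $\sF$, we take for $\omega$ the $(n-r)$-form defining $\sF$ with $dx_1\wedge\dots\wedge dx_r\wedge\omega=dx_1\wedge\dots\wedge dx_n$. Then, on any model $X$,
\begin{equation}\label{dict}
K_\sF=K_X+N(\omega,0),\qquad\bK_\sF(E)+\ve(E)=\bK(E)+1-\ord_E^{\log}\omega.
\end{equation}

\section{Birational boundedness}
\begin{thm}\label{effbir}
There are positive integers $t_0$ and $m_0$, depending only on $n$, with the following property. Let $X$ be projective, $\Q$-factorial and klt of dimension $n$. Let $(\sF,D)$ be lc with $D$ reduced and $L=K_\sF+D$ nef and big. Put $\bH=\max(\bK_\sF,\lceil\ov L\rceil)$. Then $H^0(m_0(\bK+t_0\bH))$ is birational.
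\end{thm}
\begin{proof}
Note that $\ov L\le\bH\le\bK_\sF+\ve$. Fix a positive integer $t$.
\begin{enumerate}
\item The divisors with $(\bK+t\bH)(E)<\ov{K_X+tL}(E)$ have negative discrepancy over $X$. Let $\pi:Y\to X$ be a $\Q$-factorial extraction of exactly these. Then
\[K_Y+t\bH_Y=K_Y+B+t\pi^*L,\qquad B\ge0,\qquad K_Y+B\le\pi^*K_X.\]
So this is the log canonical divisor of a klt pair with big boundary, and we may run its MMP. The inequality $\ov{K_Y+t\bH_Y}\le\bK+t\bH$ holds on $Y$, hence on the output $Y'$. Write $\bH_{Y'}=K_\sF+D'$, $N=N(\omega,0)$ and $s=\frac t{1+t}$. By \eqref{dict}, the inequality on $Y'$ gives
\[A_{Y'}(E)\ge\tfrac1{1+t}+s\big(\nu_{Y',0}(E)+\ord_ED'\big)\quad\text{for all }E.\]
In particular, $Y'$ is $\frac1{1+t}$-lc by \eqref{gkkp}.

\item Suppose that $Y'\to Z$ is a Mori fibre space. Then $K_{Y'}+s(N+D')$ is anti-ample over $Z$, while $K_{Y'}+N+D'$ is big and hence ample over $Z$. Over an affine open subset of $Z$, Proposition~\ref{member} gives $G\in|mN|$ with $(Y',s(D'+\frac1mG))$ lc. If $t$ is large in terms of $n$, then $(Y',D'+\frac1mG)$ is lc by Theorem~\ref{bg}(5). For some $s'\in(s,1)$, the boundary $s'(D'+\frac1mG)$ makes a general fibre log Calabi--Yau. By Theorem~\ref{bg}(5) again, such numbers $s'$ do not accumulate at $1$. So this case does not occur for some $t=t_1(n)$.

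\item Hence $\bK+t_1\bH$ dominates a nef b-divisor. For $t_0=t_1+1$, the divisor $K_Y+t_0\bH_Y$ is therefore big. Apply Theorem~\ref{bg}(3) to it on $Y'$.\qedhere
\end{enumerate}
\end{proof}

\begin{defn}
Let $\mathcal L(n,v,w)$ be the set of triples $(X,\sF,D)$ as in Theorem~\ref{effbir} with $L^n=v$, $K_X\cdot L^{n-1}\le w$ and $D\cdot L^{n-1}=0$. We put $\bL=\ov L$.
\end{defn}

\begin{prop}\label{birbdd}
Every sequence $(X_i,\sF_i,D_i)$ in $\mathcal L(n,v,w)$ has a subsequence with the following property. There are a smooth projective family $\cW\to T$, a foliation $\sG$ tangent to the fibres and saturated on each of them, a relative snc divisor $\Sigma$, and a generic sequence $(t_i)$ such that $(X_i,\sF_i)$ is birational to $(\cW,\sG)_{t_i}$, and $\Sigma_{t_i}$ contains every $E\subset\cW_{t_i}$ with $\bL_i(E)>\bK_{\sF_i}(E)$.
\end{prop}
\begin{proof}
Let $U\subset H^0(X,m_0(K_X+t_0L))$ be the birational space of Theorem~\ref{effbir}. By \eqref{W1}, the graph of the Gauss map of its image is defined by sections of $aK_X+bL$, where $a$ and $b$ are bounded. It has bounded degree by Lemma~\ref{ineq}(3).

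Let $Y$ be a resolution of $X$ on which $U$ has free moving part $M$. Let $\Sigma$ be the sum of the $E\subset Y$ with $\bL(E)>\bK_\sF(E)$. These are exceptional over $X$ or components of $D$, so $\Sigma\cdot\bL^{n-1}=0$. By Lemma~\ref{ineq}(3), $\vol(K_Y+\Sigma+2(2n+1)M)$ is bounded. By \cite[Lemma 3.2]{HMX13}, so is $\Sigma\cdot M^{n-1}$. Thus the images of $(Y,\sF,\Sigma)$ lie in finitely many families. Pass to a subsequence which is generic in its closure, resolve the generic fibre, and shrink the base.
\end{proof}

\section{Log canonical foliations of rank one}\label{s:one}
Let $\sG$ have rank one on $W$, let $D$ be reduced with non-invariant components, and let $H=K_\sG+D$ be $\Q$-Cartier. On a local quasi-\'etale cover trivializing $H$, the map $\cO(-H)\to T_W$ is a vector field $\partial$. For a valuation $\xi$, put $\wt_\xi=\inf_{f\ne0}(\xi(\partial f)-\xi(f))$. A computation at the generic point of a divisor $E$ gives
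\[\wt_E=\ov H(E)-\bK_\sG(E)-\ve(E).\]
So $(\sG,D)$ is lc if and only if $\wt_E\le0$ for all $E$. On a smooth cover, this means that the linear part of $\partial$ at each zero is not nilpotent \cite[Fact I.ii.4]{MP13}.

\subsection{Log canonical singularities}
For $n\le3$, the following theorem is contained in the work of Seidenberg and of McQuillan and Panazzolo \cite{MP13}.

\begin{thm}\label{res}
Let $W$ be projective, $\Q$-factorial and klt. There is a projective birational morphism from a $\Q$-factorial klt variety $W'$ to $W$ such that $(\sG,D')$ is lc, where $D'$ is the strict transform of $D$ plus the non-invariant exceptional divisors.
\end{thm}
\begin{proof}
Let $\tau$ be the supremum of the $t$ with $A_W(E)\ge t\wt_E$ for all $E$. If $\tau=\infty$, we are done, so assume that $\tau<\infty$.
\begin{enumerate}
\item Work on a local cover on which $H$ is trivial and $K_W$ has a generator $\Omega$. Let $\fa_k$ be the ideal generated by the products $\partial^{k_1}f_1\cdots\partial^{k_j}f_j$ with $f_i$ regular and $\sum k_i\ge k$. This is the smallest multiplicative filtration with $\partial\fa_k\subset\fa_{k+1}$. It does not depend on the generator $\partial$, so its invariants form a graded sequence on $W$, also denoted by $\fa_\bullet$. We have $\xi(\fa_\bullet)\ge\wt_\xi$, so $0<\mathrm{lct}(\fa_\bullet)\le\tau$.

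Let $Z$ be the non-klt locus of $(W,\fa_\bullet^{\mathrm{lct}(\fa_\bullet)})$. A finite lc threshold of a graded sequence on a klt variety is computed by a quasi-monomial valuation \cite[Theorem 1.1]{Xu20}. Localizing, we find such a valuation $\xi$ centred at the generic point of any given component of $Z$. Normalize it so that $\xi(\fa_\bullet)=1$.

\item \emph{Claim.} The number $c=\wt_\xi$ equals $1$.

Suppose that $c<1$. As $\xi$ is quasi-monomial, $\partial$ induces a nonzero derivation $\bar\partial$ of degree $c$ on $\mathrm{gr}_\xi\cO$. It is locally nilpotent, since $\xi(\partial^jf)\ge j$. For $0<\eta<1-c$, put
\[\xi_\eta(f)=\min_j\big(\xi(\partial^jf)-j(c+\eta)\big).\]
This is the Gauss valuation of $\exp(z\partial)f$, so it is a valuation, and $\xi_\eta(\fa_k)\ge k$. For a fixed $f$ and small $\eta$, we have $\xi_\eta(f)=\xi(f)-\eta\deg\bar f$. Here $\bar f$ is the initial form and $\deg\bar f=\max\{j:\bar\partial^j\bar f\ne0\}$.

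Choose regular $f_1,\dots,f_n$ with algebraically independent initial forms, $\deg\bar f_1=1$, and $\deg\bar f_j=0$ for $j>1$. Their initial forms for $\xi_\eta$ are also independent when $\eta$ is small. Write $df_1\wedge\dots\wedge df_n=J\Omega$. Then $A_W(\xi)=\sum\xi(f_j)-\xi(J)$, and likewise for $\xi_\eta$. Taking the Lie derivative,
\[(\partial J+J\dv_\Omega\partial)\,\Omega=\sum_jdf_1\wedge\dots\wedge d\partial f_j\wedge\dots\wedge df_n.\]
Each coefficient on the right has value greater than $\xi(J)+c$. For $j>1$ this is because $\bar\partial\bar f_j=0$. For $j=1$ it is because $\ker\bar\partial$ has transcendence degree $n-1$. Hence $\bar J$ divides $\bar\partial\bar J$, which forces $\deg\bar J=0$. So $A_W(\xi_\eta)=A_W(\xi)-\eta$, contradicting the choice of $\xi$.

\item Thus $\tau=\mathrm{lct}(\fa_\bullet)$ and $A_W(\xi)=\tau\wt_\xi$. On a cone of monomial valuations with coordinates $y_j$, the function $A_W$ is linear and $\wt_\xi=\min_j\xi(\partial y_j/y_j)$ is piecewise linear, both over $\Q$. So $\tau$ is rational, and each component of $Z$ is the centre of a divisor $E_j$ with $A_W(E_j)=\tau\wt_{E_j}$. These divisors are exceptional, and they are lc places of $(W,\fa_\bullet^\tau)$. Approximating $\fa_\bullet^\tau$ by klt pairs, we can extract any set of them \cite[Corollary 1.4.3]{BCHM10}, and the reduced exceptional divisor is then an lc boundary.

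\item \emph{Claim.} $\tau$ belongs to an ACC set depending only on $n$.

Let $\pi:Y\to W$ extract $E=E_1$. Put $s=\frac\tau{1+\tau}$ and $N=N(\omega,E)$. By \eqref{dict}, the inequality $A_W\ge\tau\wt$ says that $A_W\ge s(\nu_{W,0}+\ord D)$, and equality holds at $E$. Hence $K_Y+E+s(N+D_Y)$ is a pullback from $W$. As $-(K_Y+E)$ is $\pi$-ample, Proposition~\ref{member} applies to $(Y,E)$ over affine open subsets of $W$. Pushing forward, $(W,s(D+\frac1m\pi_*G))$ is lc and has $E$ as an lc place. So $s/m$ is an lc threshold as in Theorem~\ref{bg}(5).

\item Now extract all the $E_j$, and add the non-invariant ones to $D$. Since $W$ is $\Q$-factorial, the preimage of $Z$ is $\bigcup E_j$. The function $A_W-\tau\wt$ vanishes only on divisors centred in $Z$, and it increases by $\ord(\sum E_j)$. So it becomes positive on every divisor. The new threshold is infinite or, by (3), attained by a divisor. It is therefore greater than $\tau$. By (4), this process stops.\qedhere
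\end{enumerate}
\end{proof}

\begin{lem}\label{dicr}
Let $\partial$ be a vector field on a smooth variety with $\wt\le0$, and let $E$ be a non-invariant exceptional divisor. Then $\wt_E=0$, and the centre $Z$ of $E$ is a component of the zero locus of $\partial$.
\end{lem}
\begin{proof}
If $\partial$ did not vanish on $Z$, then $n-1$ local first integrals would be independent on $E$, although $\dim Z\le n-2$. So $\partial\mathfrak m_Z\subset\mathfrak m_Z$. At a general point of $E=(y=0)$, write $\partial=uy^{1-k}\partial_y$, where $u$ is a unit and $k\ge0$. Then $\partial$ lowers $\ord_E$ on $\mathfrak m_Z$ by exactly $k$, so $k=0$.

Now $\partial$ is injective and $\C(Z)$-linear, hence bijective, on each graded piece of $\mathfrak m_Z\subset\cO_Z$ for $\ord_E$. Functions of large order lie in $\mathfrak m_Z^2$, so $\partial\mathfrak m_Z$ generates $\mathfrak m_Z$.
\end{proof}

\begin{lem}\label{orb}
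Let $(\sG,D)$ be lc on a normal projective variety $W$. There is a projective birational morphism $\pi:W'\to W$ such that $W'$ has quotient singularities, every divisor exceptional over $W'$ is invariant, and $\pi^*H=K_\sG+D'$, with $D'$ as in Theorem~\ref{res}.
\end{lem}
\begin{proof}
Take functorial resolutions of the local index one covers of $H$. Their quotients glue. The field $\partial$ lifts and is tangent to the exceptional divisors. These have $\wt\ge0$, hence $\wt=0$, which gives the formula for $\pi^*H$.

A non-invariant exceptional divisor over a smooth lc point is the weighted blowup given by the eigenvalues \cite[Fact III.i.3]{MP13}. So it is determined by its centre, and there are finitely many by Lemma~\ref{dicr}. We extract them by repeatedly blowing up their centres, which are invariant, and resolving functorially.
\end{proof}

\subsection{Openness of nefness}
We view a variety with quotient singularities as a smooth orbifold. The next proposition uses McQuillan's analysis of negative curves \cite{McQ24}; compare \cite{Bru01} for surfaces.

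\begin{prop}\label{nefopen}
Let $(\cW,\sG,D)\to T$ be a projective family whose geometric generic fibre has quotient singularities, is lc, and has $H$ nef. Then $H_t$ is nef for all $t$ in a dense open subset of $T$.
\end{prop}
\begin{proof}
Shrink $T$ so that the orbifold is smooth over $T$, the zero scheme of $\partial$ is flat over $T$, and no linear part is nilpotent. For very general $t$, the divisor $H_t$ is nef. Suppose that some $H_t$ is not. By the cone theorem for lc foliated pairs of rank one \cite{CS25}, there is an invariant curve $C\subset\cW_t$ with $H\cdot C<0$. We get a contradiction by deforming a multiple of $C$ to all nearby fibres.
\begin{enumerate}
\item The field $\partial$ does not vanish along $C$. Otherwise the characteristic polynomial of its linear part would give a nonzero section of a multiple of $H|_C$. Let $\phi:\mathcal C\to\cW_t$ be the orbifold normalization of $C$, of genus $g$. Let $e_x$ be the orbifold order at $x$ and $k_x$ the vanishing order of the induced field. Then
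\[0>2g-2+\sum_x\Big(1-\frac1{e_x}+\frac{k_x}{e_x}\Big).\]
So $\mathcal C$ is covered by a weighted projective line, and there is at most one zero. If there is none, we are done by Reeb stability. Otherwise there is one zero $p$, and $\mathcal C\setminus p$ has finite fundamental group.

\item \emph{Claim.} The eigenvalue of $\partial|_{\mathcal C}$ at $p$ is nonzero.

Suppose that it is zero. We may replace $\mathcal C$ by the weighted projective line. The Lie derivative gives an operator $\nabla:\mathcal E\to\mathcal E\otimes\phi^*\cO(H)$ on $\mathcal E=\ker(\phi^*\Omega^1\to\Omega^1_{\mathcal C})$. The bundle $\mathcal E$ splits, so it has a connection whose only pole is a logarithmic one at $p$. Contracting this with $\partial$ gives an operator $\nabla_0$ which vanishes at $p$. The difference $\nabla-\nabla_0$ is linear, and it is nilpotent since $\deg\phi^*H<0$. So the linear part of $\partial$ is nilpotent on $\mathcal E_p$. It is zero on the quotient $(\phi^*\Omega^1/\mathcal E)_p$, a contradiction.

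\item In a small chart at $p$, after scaling $\partial$, we can parametrize the branch by a map $\gamma$ with $\gamma_*(x\partial_x)=\partial$. Let $\varphi_z$ be the flow of $\partial$ on the total space. For some $k$ and all small $r$, the $k$-fold loop $\gamma(|x|=r)$ bounds a holomorphic disc in $\mathcal C\setminus p$. This disc lifts to nearby leaves. So each point $q$ near $\gamma(r)$ has a period $\theta$ near $2\pi ik$, and the loop $\{\varphi_{a\theta}(q):0\le a\le1\}$ bounds a nearby disc in its leaf.

Choose $\rho\in(0,1)$ which is not the real part of an eigenvalue at $p$. By flatness, each nearby fibre contains a zero $p'$ close to $p$. The $\rho$-strong unstable manifolds of the real flow at these zeros vary continuously \cite{HPS77}, and that of $p$ contains $\gamma$. So we can choose $q$ in that of $p'$. The map $z\mapsto\varphi_z(q)$ on the half-strip $\{a\theta-b:0\le a\le1,\ b\ge0\}$ then stays in the chart. It descends to a bounded map from a punctured disc, which extends over the puncture.

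The two discs form a rational curve in the fibre of $p'$. It is homologous to a positive multiple of $C$.\qedhere
\end{enumerate}
\end{proof}

\subsection{Boundedness}
\begin{thm}\label{key1}
Every sequence of triples of rank one in $\mathcal L(n,v,w)$ has a subsequence with the following property. There are a smooth projective foliated family $\cY\to T$, a $\Q$-divisor $P$ on $\cY$, and a generic sequence $(t_i)$ such that $(X_i,\sF_i)$ is birational to $\cY_{t_i}$ and $\bL_i=\ov{P_{t_i}}$.
\end{thm}
\begin{proof}
We divide the proof into four steps.
\begin{enumerate}
\item Take the family of Proposition~\ref{birbdd}. Apply Theorem~\ref{res} and Lemma~\ref{orb} to its geometric generic fibre and the non-invariant part of $\Sigma$. Spread out the result $(W,\sG,D)$, and let $W_i$ be the fibre over $t_i$. Keep only the components $E$ of $D$ with $\bL_i(E)>\bK_{\sF_i}(E)$; along a subsequence this set does not depend on $i$. After shrinking $T$, all fibres are lc. By Lemma~\ref{ineq}(1), $\bL_i\le\ov{H_i}$.

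\item \emph{Claim.} The least log discrepancy $A_{W_i}(E)$ of a non-invariant exceptional divisor $E$ over $W_i$ tends to infinity.

We may work on one of finitely many smooth charts. Blow up the smooth locus of each component of codimension at least two of the zero locus of $\partial$, each separately, and repeat this $k$ times. On the generic fibre, $\partial$ vanishes on none of the new divisors, since they are invariant and have $\wt\le0$. For $i\gg0$, this construction and this property specialize to $t_i$. By Lemma~\ref{dicr}, the centre of $E$ is blown up at each of the $k$ stages, and $E$ never appears. So its discrepancy over the chart is at least $k$.

\item \emph{Claim.} $\vol(H)\le v$ on the generic fibre.

Let $\pi:Y\to W$ be a resolution, spread out over $T$, and fix $s>0$. Let $E$ be a divisor on $X_i$ with $E\cdot L_i^{n-1}>0$, so that $\bL_i(E)=\bK_{\sF_i}(E)$. If $E$ is invariant or lies on $W_i$, then $\ov{H_i}(E)\le\bL_i(E)$. Otherwise $\ov{H_i}(E)\le\bL_i(E)+1$, and by (2) the discrepancy of $E$ over $Y_i$ is at least $s$ for $i\gg0$. Hence
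\[(K_{Y_i}+s\pi^*H_i)\cdot\bL_i^{n-1}\le w+sv\quad\text{for }i\gg0.\]
By Lemma~\ref{ineq}(3) and semicontinuity, $\vol(K_Y+s\pi^*H)\le|w+sv|^n/v^{n-1}$. Let $s\to\infty$.

\item The divisor $H$ is pseudo-effective, since the $H_i$ are big. McQuillan's theorem \cite[IV.e--IV.f]{McQ24} states that an lc foliated pair of rank one on a smooth orbifold with projective coarse space is transformed, by contractions and flips within this class, into a nef model or a Mori fibre space. We obtain a birational contraction $W\dashrightarrow W'$ with $H'$ nef and $H'^n=\vol(H)\le v$.

By Proposition~\ref{nefopen}, $H'_i$ is nef for $i\gg0$. By Lemma~\ref{ineq}(1), $\bL_i\le\ov{H_i'}$, and by Lemma~\ref{ineq}(2) and (6) equality holds. Take for $\cY$ a resolution of $W'$.\qedhere
\end{enumerate}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A} and Corollary~\ref{C}]
It suffices to treat a subsequence of any given sequence.

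Let $X_i$ be normal, with $K_{\sF_i}$ ample. Lemma~\ref{orb} gives crepant models in $\mathcal L(n,v,w)$, to which we apply Theorem~\ref{key1}. Since $\bL_i$ descends to $\cY_{t_i}$, the map $\cY_{t_i}\to X_i$ is a morphism. This proves Corollary~\ref{C}(1).

If $X_1$ is of klt type, it has rational singularities. So $kP_{t_1}$ is free and $H^1(\cY_{t_1},kP_{t_1})=0$ for sufficiently divisible $k$. Hence $kP$ is relatively free over a neighbourhood of $t_1$. For $i\gg0$, $X_i$ is the fibre of the relative ample model of $P$. So a fixed multiple of $K_{\sF_i}$ is very ample, which proves Theorem~\ref{A}.

A minimal partial du Val resolution $(Y_i,\sG_i,D_i)\to X_i$ belongs to $\mathcal L(2,v,w)$, and $K_{\sF_i}$ is numerically ample \cite[Sections 2 and 3]{Che21b}. So $\cY_{t_i}\to X_i$ is a resolution. It dominates the minimal resolution, and hence $Y_i$. Its exceptional curves are the $P_{t_i}$-trivial ones. By Kodaira's lemma, these come from finitely many curves on the generic fibre. Along a subsequence, the set of those contracted on $Y_i$ is constant, as is the set of those forming $D_i$. Artin's criterion for contracting curves projectively to rational singularities is numerical. So the contraction exists on the generic fibre and spreads out. This proves Corollary~\ref{C}(2).
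\end{proof}

\section{Linear series closed under Wronskians}
Let $\sF$ be a foliation of any rank $r$ on $K$.

\begin{defn}
A \emph{closed system} is a bigraded algebra of subspaces $V_{a,b}\subset K$, $a,b\ge0$, such that
\begin{enumerate}
\item $V_{a,b}\subset H^0(W,aK_W+bK_\sF)$ for a fixed smooth model $W$, and
\item for every $p$, $\Wr^\sF_p$ maps $V_{a,b}$ to $V_{Na,Nb+e}$ and $\Wr^T_p$ maps it to $V_{Na+e,Nb}$, where $N$ and $e$ are taken for rank $r$ and rank $n$ respectively.
\end{enumerate}
\end{defn}

\begin{thm}\label{wr}
Let $\bL\le\bK_\sF$ be semiample and big, and let $U_0\subset H^0(m_0(\bK+t_0\bK_\sF))$ be birational. There is a $\kappa>0$ with the following property. For every closed system with $U_0\subset V_{m_0,m_0t_0}$ and every rational $t\ge t_0$, there exist $k$ and $0\le\bG\sim_\Q\kappa\bL$ such that
\[t\bL\le\tfrac1k\bM(V_{k,kt})+\bG.\]
\end{thm}
\begin{proof}
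Put $\bP_0=\frac1{m_0}\bM(U_0)$ and $\bP=\bP_0+(t-t_0)\bL$, so that $\bP\le\bK+t\bK_\sF$. Write $V_k=V_{k,kt}$. Until the last step, assume that some $V_k$ is birational.

The b-divisors $\bQ_l=\frac1{l!}\bM(V_{l!})$ are semiample, increasing and bounded above. So the limits
\[\mu=\lim\bQ_l^n>0,\qquad\ell(\mathbf D)=\lim\mathbf D\cdot\bQ_l^{n-1}\]
exist for all Cartier $\mathbf D$. The functional $\ell$ is non-negative on effective b-divisors, and $\ell(\bQ_l)\le\mu$.

For a smooth model $Y$, let $\bJ_Y\le\bK_\sF$ be the Cartier b-divisor generated by the image of $\Omega_Y^r\to\cO_Y(K_\sF)$. It increases with $Y$. If $A$ is very ample on $Y$ and $U=H^0(Y,A)$, then the Wronskians $\Wr_1^\sF$ and $\Wr_1^T$ of elements of $U$ generate $(r+1)\ov A+\bJ_Y$ and $(n+1)\ov A+\ov{K_Y}$ respectively.
\begin{enumerate}
\item Put $c=((r+1)t+n+1)^{-1}$. Suppose that $gU^p\subset V_k$, and that $j=cp$ and $tj$ are integers. We claim that
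\[-\dv g+p\ov A+j(\ov{K_Y}+t\bJ_Y)\le(k+j)\bQ_l\quad\text{for }l\gg0.\]
Write $p=p_1+p_2$ with $p_1=(r+1)tj$ and $p_2=(n+1)j$. Let $h$ and $h'$ be Wronskians $\Wr_1^\sF$ and $\Wr_1^T$ of elements of $U$. Apply \eqref{W2} in order $p_1$, with $g$ replaced by $gu$ for $u\in U^{p_2}$. The powers $u^N$ span $U^{Np_2}$, so
\[(gh^{tj})^NU^{Np_2}\subset V_{Nk,N(k+j)t}.\]
Now apply \eqref{W2} to $\Wr^T_{Np_2}$. We get $(gh^{tj}h'^j)^{NN'}\in V_{NN'(k+j)}$ for some $N'$. Varying $h$ and $h'$ proves the claim.

\item \emph{Claim.} For all $Y$ and $l_1$, the b-divisor $\bJ'=\max(\ov{K_Y}+t\bJ_Y,\bQ_{l_1})$ satisfies $\ell(\bJ')\le\mu$.

The inequality in (1) clearly remains true with $\bJ'$ in place of $\ov{K_Y}+t\bJ_Y$. Fix $l\gg0$ and a small rational $\epsilon>0$. The section ring of $l!\bQ_l$ is the normalization of the ring generated by $V_{l!}$. Taking an element $f\ne0$ of degree $k_0$ in the conductor, we get
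\begin{equation}\label{cond}
fgU^{\epsilon d}\subset V_{d+k_0}\quad\text{for all }g\in H^0\big(d(\bQ_l-\epsilon\ov A)\big)
\end{equation}
and all sufficiently divisible $d$. Let $d\bM_d$ be the moving part of $d(\bQ_l-\epsilon\ov A)$. By (1),
\[\ell(\bM_d)+\epsilon\ell(\ov A)+c\epsilon\ell(\bJ')\le(1+c\epsilon+k_0/d)\mu.\]
Let $d\to\infty$ and then $l\to\infty$. By Fujita approximation and Lemma~\ref{ineq}(3) and (4), the first term is in the limit at least
\[\mu\big(1-n\epsilon\ell(\ov A)/\mu\big)^{1/n}=\mu-\epsilon\ell(\ov A)-O(\epsilon^2).\]
Comparing the terms of order $\epsilon$ proves the claim.

\item \emph{Claim.} The semiample b-divisor $\bR_l=\max(\bP,\bQ_l)$ satisfies $\ell(\bR_l)\le\mu$.

Both $\ov{K_Y}$ and $\bJ_Y$ increase with $Y$, so $\ell(\ov{K_Y})$ is bounded above by (2). Given $\eta>0$, choose $Y$ such that $\ell(\ov{K_{Y'/Y}})\le\eta$ for all smooth $\pi:Y'\to Y$. Take $l_1=l$ in (2), and choose $Y'$ so that $\bJ'$ descends to it.

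At the generic point of a divisor of $Y'$, the map $\Omega^1_{Y'}\to\sF^*$ is surjective. So the colength of the image of $\pi^*\Omega_Y^1$ in $\sF^*$ is at most its colength in $\Omega^1_{Y'}$. In other words, $K_\sF\le\bJ_Y+K_{Y'/Y}$ on $Y'$. By Lemma~\ref{ineq}(1), $\bR_l\le\bJ'+(1+t)\ov{K_{Y'/Y}}$. Thus $\ell(\bR_l)\le\mu+(1+t)\eta$.

\item We now have $\bQ_l^n\le\bR_l\cdot\bQ_l^{n-1}\le\mu$. So $\bR_l^n\to\mu$ by Lemma~\ref{ineq}(2) and (3). By Lemma~\ref{ineq}(5), $\bQ_l-(1-\eta)\bR_l$ is big for any $\eta>0$ and $l\gg0$. Choose a principal $\Q$-divisor $\mathbf G$ with $\bQ_l-(1-\eta)\bR_l+\mathbf G\ge0$. Then
\[0\le\bR_l-\bQ_l\le\eta\bR_l+\mathbf G.\]
The $\bR_l$ are bounded above, so $\bL-\eta\bR_l$ is big for small $\eta$. Hence $\bP\le\bQ_l+\bG_1$ with $0\le\bG_1\sim_\Q\bL$. Also $t\bL-\bP=t_0\bL-\bP_0\le\bG_0$ for some $0\le\bG_0\sim_\Q\kappa_0\bL$ which does not depend on $t$. Take $\kappa=\kappa_0+1$.

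\item It remains to show that some $V_k$ is birational, for every $t$. This holds for $t_0$. Fix $Y$, $A$ and $\epsilon>0$ with $\frac12\bP_0-\epsilon\ov A$ big. If it holds for $t$, then $\bQ_l-\epsilon\ov A$ is big for $l\gg0$ by (4). By \eqref{cond} and \eqref{W2}, $V_{k,kt'}\ne0$ for some $k$ and some $t'\ge t+\frac\epsilon{2(r+1)}$. Multiplying powers of such an element by powers of $U_0$, we get the assertion on $[t_0,t')$. Since $\epsilon$ does not depend on $t$, we are done.\qedhere
\end{enumerate}
\end{proof}

\section{Canonical foliations of arbitrary rank}\label{s:any}
\subsection{Deforming a polarization}
Let $X$ be projective, $\Q$-factorial and klt, with a fixed transcendence basis $x_1,\dots,x_n$. Let $L$ be an integral divisor which is the pullback of an ample divisor by a small morphism $X\to\bar X$, where $\bar X$ is of klt type. Put $\bL=\ov L$, $v=L^n$ and $w=K_X\cdot L^{n-1}$.

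A \emph{degeneration to $X$} consists of a smooth pointed curve $(C,0)$, a smooth projective geometrically connected variety $Y$ over $\C(C)$, and a divisor $S$ of multiplicity one over $0$, on some model of $Y$, with $\C(S)=\C(X)$. We define $K_Y$ using lifts of the $x_j$. For a finite-dimensional $\C(C)$-subspace $U\subset\C(Y)$, let $U|_S\subset\C(X)$ be the reduction of the lattice $U\cap\cO_S$.

\begin{prop}\label{deform}
There are positive rational numbers $\epsilon$, $\delta$ and $s_0$, depending only on $X$, $L$ and the $x_j$, with the following property. Let $Y$ be a degeneration to $X$, $H$ an integral divisor on $Y$, and $M$ a divisor on $Y$ with $\ov M=\gamma\bM(U)$, $\gamma\in\Q_{>0}$. Let $0\le c\le1$ and $s\ge s_0$ be rational. Suppose that $F=cK_Y+sH-M$ is effective with snc support, and put $B=\min(F,1-\epsilon)$. Assume that
\begin{enumerate}
\item[(a)] $s\bL\le\gamma\bM(U|_S)+\bG$ for some $0\le\bG\sim_\Q\delta\bL$, and
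\item[(b)] $\vol(K_Y+B+M)\le vs^n+n(w+\delta)s^{n-1}$.
\end{enumerate}
Then there is a birational contraction $Y\dashrightarrow Y'$ such that the pushforward $H'$ of $H$ is semiample and $H'^n=v$.
\end{prop}
\begin{proof}
Choose $I$ such that $IK_X$ is Cartier and $IL$ is Cartier on $\bar X$. Put $s_1=2nI+1$ and $\epsilon=\frac1{3I}$. Let $X^c$ be a minimal model over $\bar X$ of a resolution. By the bound on lengths of extremal rays, $K_{X^c}+2nIL$ is nef. Put
\[\bM_0=\gamma\bM(U|_S),\qquad\bN'=\ov{K_{X^c}}+s\bL-\bG.\]
For $\delta\le1$, the b-divisor $\bN'-(s-s_1)\bL$ is nef, and $\bN'\le\bK+\bM_0$.
\begin{enumerate}
\item Extend $Y$ to a smooth $\cY\to C$ containing $S$ such that $\Delta=B+(\cY_0)_{\rm red}$ has snc support and a basis of the lattice $U\cap\cO_S$ defines a morphism. This basis extends $M$ to a semiample divisor which restricts to $\bM_0$ on $S$. Define $K_\cY$ by $\frac{du}u\wedge dx_1\wedge\dots\wedge dx_n$, where $u$ is a parameter at $0$.

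Run a $(K_\cY+\Delta+M)$-MMP with scaling over $C$, viewing $M$ as the nef part of a generalized pair \cite{BZ16}. Subtracting a small multiple of $\cY_0$ turns it into the MMP of a klt pair with big boundary, so it terminates. At each stage the transform $S'$ of $S$ is normal, and adjunction gives
\[N:=(K+\Delta+M)|_{S'}=K_{S'}+\Theta+(\bM_0)_{S'}\ge\bN'_{S'},\qquad\Theta\ge0.\]
So $N$ is big, and $S'$ is not covered by negative curves. Thus $S$ is never contracted, and we end with a good minimal model $\cX\to C$. From now on $S'\subset\cX$ and $\bN=\ov N$. We have $\bN'\le\bN$ and $\bN^n\le\vol(K_Y+B+M)$.

\item Let $R=(\bN-\bN')_X\ge0$. By Lemma~\ref{ineq}(2) and (b),
\[(s-s_1)^{n-1}R\cdot L^{n-1}\le\bN^n-\bN'^n\le n\delta(1+v)s^{n-1}+O(s^{n-2}).\]
So $R\cdot L^{n-1}=O(\delta+1/s)$. In a fixed embedding of $\bar X$, a prime divisor of degree $d$ lies on a hypersurface of degree $d$ not containing $\bar X$. Hence $R\le\Gamma'\sim_\Q O(\delta+1/s)L$ for some $\Gamma'$. By Lemma~\ref{ineq}(1),
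\begin{equation}\label{sandwich}
\ov{K_{X^c}}-\bG\le\bN-s\bL\le\ov{K_X}+\ov{\Gamma'}.
\end{equation}
The lc thresholds of the members of $|L|_\Q$ have a positive lower bound. So for small $\delta$ and large $s_0$,
\[(\bG+\ov{\Gamma'})(E)\le\tfrac1{I+2}A_X(E)\quad\text{for all }E.\]

\item For a prime divisor $E\subset S'$, (a) and \eqref{sandwich} give
\[0\le\Theta(E)\le1-\tfrac{I+1}{I+2}A_X(E).\]
As $A_X(E)\in\frac1I\mathbb Z_{>0}$, we get $A_X(E)\le1$ and $\Theta(E)<1-\epsilon$. Since $\cX$ is $\Q$-factorial, a component of $\Delta-S'$ of coefficient $b$ which meets $S'$ gives a coefficient at least $b$ in $\Theta$. Therefore $\cX_0=S'$, and all components of $B$ of coefficient $1-\epsilon$ have been contracted. Thus $B=F$ on $\cX$. Moreover, $\cX$ is smooth at the codimension one points of $S'$. So $H|_{S'}$ is integral, and
\[N=(1+c)K_{S'}+sH|_{S'}.\]
By \eqref{sandwich} and $A_X(E)\le1$, the coefficients of $s(H|_{S'}-\bL_{S'})$ are bounded independently of $s$ and $Y$. They lie in $\frac sI\mathbb Z$. Hence $H|_{S'}=\bL_{S'}$ if $s_0$ is large.

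\item \emph{Claim.} $\bL$ descends to $S'$.

Let $\pi:Z\to X$ be a $\Q$-factorial extraction of the divisors of $S'$ which are exceptional over $X$; it exists by (3). Write $\bN_Z=K_Z+\Theta_Z+s\pi^*L-\bG_Z$. Then $\Theta_Z\ge0$, since it is at least $\Theta$ along divisors of $S'$ and equals $R$ along divisors of $X$. By (2), $(Z,\Theta_Z)$ is klt. Let $Z'$ be a minimal model of this pair over $\bar X$, and put
\[\bN''=\ov{K_{Z'}+\Theta_{Z'}}+s\bL-\bG.\]
As before, $\bN''-(s-s_1)\bL$ is nef, and $\bN''$ is semiample. Since $Z\dashrightarrow S'$ is a contraction, $\bN$, $\bN_Z$ and $\bN''$ have the same section ring. So $\bN=\bN''$. Thus $\bL$ and $\bN-\bL$ are nef, and their sum descends to $S'$. It follows that $\bL$ is numerically trivial over $S'$, and the negativity lemma proves the claim.

\item So $H|_{S'}$ is the pullback of an ample divisor by a birational morphism $S'\to\bar X$. Both varieties have rational singularities. Hence $kH|_{S'}$ is free and has no $H^1$ for sufficiently divisible $k$. Therefore $kH$ is free over a neighbourhood of $0$, and $H^n=v$ on the fibres. Take for $Y'$ the generic fibre of $\cX$.\qedhere
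\end{enumerate}
\end{proof}

\subsection{Boundedness}
\begin{proof}[Proof of Theorem~\ref{B}]
It suffices to find, in any sequence $(\bar X_i,\sF_i)$, a subsequence on which a fixed multiple of $K_{\sF_i}$ is very ample. Let $X_i\to\bar X_i$ be small $\Q$-factorializations, and put $\bL_i=\ov{K_{\sF_i}}$. Then $\bL_i\le\bK_{\sF_i}$, so $\bH=\bK_{\sF_i}$ in Theorem~\ref{effbir}.
\begin{enumerate}
\item Take $(\cW,\sG)\to T$ as in Proposition~\ref{birbdd}, and let $W$ be its generic fibre. Replace $T$ by a subvariety of a Grassmann bundle, pass to a subsequence, and shrink. We may then assume that the birational spaces $U_i=H^0(m_0(\bK+t_0\bK_{\sF_i}))$ are the fibres of a subbundle $\mathcal U$ of the direct image of $m_0(K_{\cW/T}+t_0K_\sG)$. We may also assume that the same functions $x_1,\dots,x_n$ define $\bK$ and $\bK_\sG$ on all fibres.

Let $\kappa$ be given by Theorem~\ref{wr} for $(\bL_1,U_1)$, and let $\epsilon,\delta,s_0$ be given by Proposition~\ref{deform} for $X_1$. Fix a rational $c\in(0,1]$ with $c\kappa\le\delta$ and $c|w|\le\delta/2$.

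\item Let $R_{a,b}\subset\C(W)$ be the $\C(T)$-space of those $f$ whose specializations lie in $H^0(a\bK+b\bK_{\sF_i})$ for $i\gg0$. Every divisor over $W$ spreads out, so $R_{a,b}\subset H^0(a\bK+b\bK_\sG)$. By \eqref{W1}, these spaces are closed under products and Wronskians, and $R_{m_0,m_0t_0}$ contains the generic fibre of $\mathcal U$.

\item For integers $t\ge t_0$ and $k$ with $R_{k,kt}\ne0$, put $s=ct$ and
\[\bM=\tfrac ck\bM(R_{k,kt}),\qquad\mathbf F=c\bK+s\bK_\sG-\bM\ge0.\]
Choose a smooth model $Y_1$ of $W$ on which $\bM$ descends and $\mathbf F$ has snc support. Put $B_1=\min(\mathbf F_{Y_1},1-\epsilon)$. Blow up strata to obtain a model $Y$ containing all divisors of negative discrepancy for $(Y_1,B_1)$. Put $B=\min(\mathbf F_Y,1-\epsilon)$ and $M=\bM_Y$.

These data specialize to $t_i$ for $i\gg0$. Along divisors of $Y$, we have $K_Y+B+M\le(1+c)\bK+s\bK_{\sF_i}$. Along all other divisors,
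\[\ov{K_{Y_1}+B_1}+\bM\le\bK+\bM\le(1+c)\bK+s\bK_{\sF_i}.\]
So, over $t_i$, sections of multiples of $K_Y+B+M$ are sections of multiples of $(1+c)K_{X_i}+sK_{\sF_i}$. By Lemma~\ref{ineq}(3) and semicontinuity, on the generic fibre
\[\vol(K_Y+B+M)\le\frac{|sv+(1+c)w|^n}{v^{n-1}}\le vs^n+n(w+\delta)s^{n-1}\]
if $t$ is large, independently of $k$. Fix such a $t$ with $s\ge s_0$.

\item Choose a countable algebraically closed field of definition for the $t_i$ and all the data in (1)--(3). Take a smooth pointed curve $(C,0)\to(T,t_1)$ whose image contains a point which is generic over this field. The data in (2) and (3) pull back to $\C(C)$, with the same properties. The fibre $S=\cW_{t_1}$ makes each $Y$ a degeneration to $X_1$.

Wronskians commute with reduction to $S$. So $V_{a,b}=R_{a,b}|_S$ is a closed system, and it contains $U_1$. By Theorem~\ref{wr}, condition (a) of Proposition~\ref{deform} holds for some $k$, with $U=R_{k,kt}$ and $\gamma=c/k$. Condition (b) holds by (3). Apply the proposition with $H=K_\sG$, and pass to the ample model of $H'$. We find that the generic fibre over $C$ has a normal projective model on which $K_\sG$ is ample and $K_\sG^n=v$.

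\item By the choice of $C$, this model spreads out over a variety dominating $T$. So there is an $m$ such that, for $i\gg0$, $(\bar X_i,\sF_i)$ has a normal projective model $(Z_i,\sG_i)$ with $mK_{\sG_i}$ very ample and $K_{\sG_i}^n=v$. As $\bL_i\le\bK_{\sF_i}$, Lemma~\ref{ineq}(1) gives $\bL_i\le\ov{K_{\sG_i}}$. By Lemma~\ref{ineq}(6), equality holds. Hence $\bar X_i\cong Z_i$, and $mK_{\sF_i}$ is very ample.\qedhere
\end{enumerate}
\end{proof}

\end{document}
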